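\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CO}{\mathcal O}
\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Si}{\Sigma}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vphi}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\Res}{Res}

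\begin{document}

\title[Mapping classes of infinite order]{Nonabelian Chern-Simons theory and mapping classes of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andersen, Masbaum and Ueno conjectured that a pseudo-Anosov mapping class has infinite order in the Chern-Simons representations of all large levels. For surfaces with boundary we prove this, for every group $SU(N)$ and all large levels $k$ with $k+N$ prime, for every mapping class which has a homological eigenvalue off the unit circle. In positive genus almost all mapping classes are of this kind. We prove two variants for closed surfaces. We deduce that every pseudo-Anosov class of every surface has a power which lifts to a finite cover where the $SU(2)$ conjecture holds at all large levels $k$ with $k+2$ prime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{s:intro}

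Witten's Chern-Simons theory \cite{Wi} attaches to a compact Lie group, a level and a surface a finite dimensional projective representation of the mapping class group. Rigorous constructions are given in \cite{RT,BHMV,Tu}. For the circle group these representations are completely understood. In Manoliu's construction by geometric quantization \cite{Man}, a mapping class acts through its effect on homology, by explicit matrices which generate a finite group. For $SU(2)$ the image is usually infinite \cite{Fu,Mb}, and the representations of all levels together are faithful modulo the center \cite{A,FWW}. Dehn twists still act with finite order, and so does every mapping class without a pseudo-Anosov piece in its Nielsen-Thurston decomposition. Andersen, Masbaum and Ueno \cite{AMU} conjectured the converse: {\em a mapping class with a pseudo-Anosov piece has infinite order in the $SU(N)$ theory at every sufficiently large level, for some coloring of the boundary.}

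The conjecture was proved for the four-holed sphere in \cite{AMU} and, for $SU(2)$, for the one-holed torus in \cite{Sa1}. Homological criteria in genus zero are given in \cite{EJ,Sa2}. In higher genus it is known for certain point-pushing maps \cite{MS}, for monodromies of fibered links whose Turaev-Viro invariants grow exponentially \cite{DK}, and, at prime levels, for the derived subgroup of the Johnson kernel \cite{D}. As far as we know, it has not been established in genus at least two for a typical mapping class, even along a subsequence of the levels.

This paper treats the {\em prime levels}, by which we mean the levels $k$ for which $p=k+N$ is prime. Let $\vphi$ be a mapping class of a surface of genus $g\geq1$. Let $P_\vphi$ be the characteristic polynomial of its action on the first homology of the closed surface obtained by capping the boundary. Our first result, Theorem (\ref{t:bdry}), concerns $SU(2)$ and a surface with boundary. It says that, for $p\geq\max(5,2g+1)$, {\em if $\vphi$ has finite order for all boundary colors, then $P_\vphi$ is congruent modulo $p$ to a product of cyclotomic polynomials}. Hence, if $P_\vphi$ has a root off the unit circle, the conjecture holds for $\vphi$ at every prime level beyond an explicit bound. Theorem (\ref{t:SUN}) gives the same conclusion, without the explicit bound, for every $SU(N)$. The hypothesis holds for a random mapping class, for every pseudo-Anosov class with orientable invariant foliations, and for the monodromy of every fibered knot whose Alexander polynomial is not a product of cyclotomic polynomials.

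On a closed surface there are no colors to choose. Theorem (\ref{t:closed}) proves the $SU(2)$ conjecture at all large prime levels when $P_\vphi$ has both a cyclotomic and a noncyclotomic factor. For a random mapping class it gives infinite order for a set of primes of density $1-1/(2^{g-1}g!)$. These criteria combine with the work of Liu \cite{Li} and Agol \cite{Ag} into a statement about all mapping classes of all surfaces, Theorem (\ref{t:virtual}): {\em $\vphi$ has a pseudo-Anosov piece if and only if a power of $\vphi$ has a lift to a finite cover which has infinite order in the $SU(2)$ theory at all large prime levels.}

We do not prove the full conjecture. Our results say nothing about composite levels. Without passing to a cover they also say nothing about classes, such as those in the Torelli group, for which all roots of $P_\vphi$ are roots of unity.

The method is arithmetic. At a prime level the theory splits into an abelian factor and a factor defined over the field of $p$-th roots of unity. A matrix of finite order over this field has a rational Brauer character at $p$. We compute the Brauer character of $\vphi$ exactly and find that its generating function over the boundary colors is, up to sign and a power of $p$, the reciprocal of a lift of $P_\vphi$ modulo $p$. It is therefore almost never rational.

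The reduction of the $SO(3)$ theory modulo $p$ was studied by Gilmer and Masbaum \cite{GM1,GM2}. They showed that its composition factors are representations of $Sp(2g,\BF_p)$ and wrote their characters as sums over colorings of a graph. Our character formula is a closed form of such a sum. We give an independent proof, which extends to $SU(N)$. It uses the coend of \cite{Ly}, the fundamental group of a symmetric category \cite{De}, and the vanishing of high symmetric powers in the Verlinde category \cite{EOV}. The prime above $p$ is also used in \cite{D}, where the argument concerns the $p$-part of the order. Here we use the part prime to $p$.

The material is arranged as follows. Sect.\ref{s:reps} recalls the $SO(3)$ representations and Brauer characters. In Sect.\ref{s:skein} we construct an invariant lattice from the skein module of the thickened surface and determine its reduction. Sect.\ref{s:char} contains the character formula. In Sect.\ref{s:order} we apply it to surfaces with boundary, to closed surfaces and to finite covers. Sect.\ref{s:SUN} treats $SU(N)$.

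All surfaces are compact, connected and oriented, and mapping classes fix the boundary pointwise.

\section{The quantum representations} \label{s:reps}

\subsection{The category over a local ring}

Let $p\geq5$ be a prime and put $d=(p-1)/2$, $\zeta=e^{2\pi i/p}$ and $K=\BQ(\zeta)$. Let $\CO$ be the localization of $\BZ[\zeta]$ at the prime generated by $1-\zeta$. Its residue field is $\BF=\BF_p$, and complex conjugation acts trivially on $\BF$.

The $SO(3)$ theory of \cite{BHMV} comes from the Kauffman bracket with $A=-\zeta$. Its modular category $\CC_K$ has simple objects $X_0=\one,X_1,\dots,X_{d-1}$, where $X_c$ is a strand carrying the Jones-Wenzl idempotent of color $2c$. The $SU(2)$ theory at level $p-2$ is the tensor product of a Galois conjugate of this theory with an abelian theory (\cite{BHMV}, Theorem 1.5). Infinite order in the $SO(3)$ theory therefore implies infinite order in the $SU(2)$ theory.

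Let $\CC\subset\CC_K$ be the $\CO$-linear category whose objects are direct sums of tensor products of the $X_c$ and whose morphisms are spanned over $\CO$ by colored ribbon graphs. The quantum integers $[1],\dots,[p-1]$ are units of $\CO$. Hence the Jones-Wenzl idempotents have coefficients in $\CO$, and the values of colored circles and of admissible theta graphs are units. The usual fusion identity thus holds in $\CC$, and we obtain:
\begin{equation} \label{e:split}
\text{every object of $\CC$ is a sum of $X_c$'s, and } \Hom(X_a,X_b)=\delta_{ab}\,\CO .
\end{equation}

The reduction $\CC_\BF$ is semisimple. Since $A$ reduces to $-1$, it is symmetric with trivial twist. It is the even part of the Verlinde category \cite{GeM,EOV}: there is a symmetric tensor functor from the tilting modules of $PGL_2$ over $\BF$ to $\CC_\BF$ which sends the Weyl module of dimension $2c+1$ to $X_c$.

Let $T$ be the set of $p$-th roots of unity different from $1$. Put $y=t+t^{-1}$ and
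\begin{equation*}
\chi_c(t)=t^c+t^{c-1}+\dots+t^{-c},
\end{equation*}
a monic polynomial of degree $c$ in $y$. The Grothendieck ring of $\CC$ is $\BZ[y]/(\chi_d)$, with $[X_c]=\chi_c$. Evaluation at any $t\in T$ is an injective ring homomorphism, so we regard the class $[Y]$ of an object as a function on $T$. A tilting module is sent to an object whose class is its character, since this holds for $X_1$, which generates the ring. For a function $F$ on $T$ we set
\begin{equation*}
\langle F\rangle=\frac1{2p}\sum_{t\in T}(2-t-t^{-1})\,F(t).
\end{equation*}
The weights in this sum are positive. We have
\begin{equation*}
(2-t-t^{-1})\chi_a\chi_b=t^{a-b}+t^{b-a}-t^{a+b+1}-t^{-a-b-1}.
\end{equation*}
Summing over $t$, and then over $a=b$, gives
\begin{equation} \label{e:orth}
\langle\chi_a\chi_b\rangle=\delta_{ab}\quad(0\leq a,b<d),\qquad
\sum_{c=0}^{d-1}\chi_c(t)^2=\frac{p}{2-t-t^{-1}}\quad(t\in T).
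\end{equation}

\begin{lem} \label{l:sym}
For $1\leq c<d$ we have, in $\CC_\BF$,
\begin{equation*}
\sum_{j\geq0}x^j\,[\Sym^jX_c](t)=\frac{1-x^p}{\prod_{i=-c}^{c}(1-xt^i)} .
\end{equation*}
In particular $\Sym^jX_c=0$ for $j\geq p-2c$.
\end{lem}

\begin{proof}
This is known \cite{EOV}; we recall the argument. For $j<p$ the $j$-th symmetric power is the image of an idempotent, so it commutes with the functor from tilting modules. Its class is thus the coefficient of $x^j$ in $\prod_i(1-xt^i)^{-1}$, and the formula holds in degrees less than $p$. The $t^i$ are distinct $p$-th roots of unity, so the right-hand side is a polynomial of degree $p-2c-1$. Hence $\Sym^{p-2c}X_c=0$, and the higher powers vanish as well.
\end{proof}

\subsection{The action of the mapping class group}

Let $\Si$ be a surface of genus $g\geq1$ with one boundary component, and let $\hat\Si$ be the closed surface obtained by adding a disc. The theory assigns to $\Si$, with boundary color $X_c$, a finite dimensional $K$-vector space $V_c$. It is spanned by colored graphs in a handlebody bounded by $\hat\Si$, with one end of color $X_c$ on the disc.

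A simple closed curve $\ga\subset\Si$ colored by $X_1$ acts on $V_c$. This operator is diagonalizable, and its eigenvalues distinguish the $d$ possible colors $a$ passing through $\ga$. The Dehn twist along $\ga$ acts by the operator $T_\ga$ which multiplies the color $a$ by $\zeta^{4a(a+1)}$. Thus $T_\ga$ is a polynomial, with coefficients in $K$, in the curve operator. Up to a scalar it is the insertion of a copy of $\ga$ with framing $\pm1$ and the Kirby color. It preserves a nondegenerate hermitian form. For these facts see \cite{BHMV,Ro}.

Given a mapping class $\vphi$, we fix an expression of $\vphi$ as a word in Dehn twists. We let $\rho_c(\vphi)\in GL(V_c)$ be the corresponding product of operators $T_\ga^{\pm1}$, using the same word for all $c$. Its projective class depends only on $\vphi$. Its determinant is a root of unity, so it has finite order if and only if its projective class has finite order.

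The projective representation $\rho_0$ is that of the closed surface $\hat\Si$. If a surface has several boundary components, we give all but one of them the color $X_0$, which amounts to capping them. We use the same notation $\rho_c$ in this case.

\subsection{Brauer characters}

Fix a prime $\fp$ above $p$ in the field of algebraic numbers. Every nonzero element of its residue field $\overline\BF$ is the reduction of a unique root of unity of order prime to $p$, which we call its {\em lift}. For a $\fp$-adic unit $\alpha$ we write $\alpha^\flat$ for the lift of its reduction.

The {\em Brauer character} $b(M)$ of an invertible matrix $M$ over $\overline\BF$ is the sum of the lifts of its eigenvalues. If $M$ is a matrix over $K$ whose eigenvalues $\alpha$ are $\fp$-adic units, we put $b(M)=\sum\alpha^\flat$. The two definitions agree when $M$ is an automorphism of an $\CO$-lattice. The Brauer character is additive on extensions and multiplicative on tensor products, and $b(M^{-1})=\overline{b(M)}$.

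\begin{lem} \label{l:rational}
If a matrix $M$ over $K$ has finite order, then $b(M)\in\BZ$.
\end{lem}

\begin{proof}
Write $M=M_1M_2$, where both factors are powers of $M$, the order $m$ of $M_1$ is prime to $p$, and the order of $M_2$ is a power of $p$. The eigenvalues of $M_2$ are congruent to $1$ modulo $\fp$, so $b(M)$ is the trace of $M_1$. This is an algebraic integer which lies both in $K$ and in $\BQ(e^{2\pi i/m})$. These fields intersect in $\BQ$.
\end{proof}

\section{The skein module of the thickened surface} \label{s:skein}

\subsection{An invariant lattice}

Let $I=[0,1]$ and choose a framed point on $\partial\Si\times I$. For an object $X$ of $\CC$, let $S(X)$ be the $\CO$-module spanned by the $\CC$-colored ribbon graphs in $\Si\times I$ with one end, of color $X$, at this point. The relations are those which hold in $\CC$ inside a ball. A mapping class $\vphi$ acts linearly on $S(X)$ through the diffeomorphism $\vphi\times id$. We put
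\begin{equation*}
\CA=\bigoplus_{a=0}^{d-1}X_a^*\otimes X_a .
\end{equation*}

\begin{prop} \label{p:lattice}
(i) We have $S(X)\cong\Hom(X,\CA^{\otimes2g})$. In particular $S(X)$ is free of finite rank. Its base changes to $K$ and $\BF$ are the skein modules of $\CC_K$ and $\CC_\BF$. \\
(ii) There is an isomorphism
\begin{equation*}
S(X_c)\otimes K\,\cong\,\bigoplus_{a,a'}\Hom_{\CC_K}(X_c\otimes X_a,X_{a'})\otimes\Hom(V_a,V_{a'})
\end{equation*}
under which $\vphi$ acts on $M\in\Hom(V_a,V_{a'})$ by $M\mapsto\rho_{a'}(\vphi)\,M\,\rho_a(\vphi)^{-1}$.
\end{prop}

\begin{proof}
(i) The manifold $\Si\times I$ is a ball with $2g$ handles. By (\ref{e:split}) the strands which cross the cocore of a handle can be fused to a sum of single strands $X_a$. What remains is a morphism in the ball. The result does not depend on the bases used in the fusion, and it is unchanged when a coupon is pushed through a cocore. This is the usual computation of the skein module of a handlebody. It uses only (\ref{e:split}), so it is valid over $\CO$, $K$ and $\BF$ alike.

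(ii) For a modular category, the skein module of a handlebody is the vector space of its boundary \cite{BHMV,Tu}. The boundary of $\Si\times I$ consists of $\Si\times\{0\}$, $\Si\times\{1\}$ and an annulus containing the marked point. The splitting axiom along the two curves $\partial\Si\times\{0,1\}$ gives the decomposition. Stacking a curve above or below a skein corresponds to composing $M$ with the curve operator on one side or on the other.

Now place the Kirby-colored curve representing $T_\ga$ above a skein $s$ and move it down through the annulus $\ga\times I$. By the handle slide property, each strand it passes is twisted once along $\ga$ \cite{Ro}. Thus the image of $s$ under the Dehn twist is $T_\ga\,s\,T_\ga^{-1}$. The assertion follows by writing $\vphi$ as a word in Dehn twists.
\end{proof}

\subsection{The reduction of the lattice}

In this subsection all objects are in the symmetric category $\CC_\BF$. There $\CA$ is a commutative Hopf algebra, the algebra of functions on the fundamental group of the category (\cite{De}, \S8). We recall what this means.

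For each object $Y$ there is a natural map $Y^*\otimes Y\to\CA$. We view it as the matrix of coefficients of an $\CA$-linear automorphism $G_Y$ of $Y\otimes\CA$. The product of $\CA$ is determined by $G_{Y\otimes Z}=G_Y\otimes G_Z$. The family $G$ is the universal tensor automorphism, with coefficients in a commutative algebra, of the identity functor. The counit $\CA\to\one$ sends $G$ to the identity. We denote its kernel by $\fm$.

The algebra $\CA^{\otimes2g}$ carries $2g$ universal automorphisms $G_1,\dots,G_{2g}$, one for each handle. These handles give a basis of the free group $\pi_1(\Si)$. An automorphism of this group acts on $\CA^{\otimes2g}$ by the algebra automorphism which replaces each $G_i$ by the corresponding word in $G_1,\dots,G_{2g}$.

Since $\CC_\BF$ is symmetric with trivial twist, a skein depends only on the homotopy class of the underlying graph. The isomorphism (\ref{p:lattice} (i)) evaluates a graph by placing on each edge the word in the $G_i$ which records the handles that the edge traverses. Therefore:
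\begin{equation} \label{e:subst}
\text{$\vphi$ acts on $S(X)\otimes\BF=\Hom(X,\CA^{\otimes2g})$ through its action on $\pi_1(\Si)$.}
\end{equation}

\begin{prop} \label{p:gr}
The ideal $\fm$ is nilpotent, and $\gr\CA=\bigoplus_j\fm^j/\fm^{j+1}$ is isomorphic to the symmetric algebra $\Sym X_1$.
\end{prop}

\begin{proof}
Write $\fm$ as a finite sum of simple objects. A summand $X_c$ with $c\geq1$ generates a nilpotent ideal, because the product of $j$ copies of it factors through $\Sym^jX_c$, and (\ref{l:sym}) applies. A summand $\one$ is an element of the ring $\Hom(\one,\CA)$. This ring has as a basis the traces of the $G_{X_a}$, so it is the Grothendieck ring modulo $p$, namely
\begin{equation*}
\BF[y]/(\chi_d)=\BF[y]/(y-2)^d .
\end{equation*}
It is local, so its elements which lie in $\fm$ are nilpotent. Hence $\fm$ is nilpotent, and $[\gr\CA]=[\CA]$.

Every $X_a$ is a summand of a tensor power of $X_1$. So $\CA$ is generated by the coefficients of $G_{X_1}$, and the coefficients of $G_{X_1}-1$ define a surjection $X_1^*\otimes X_1\to\fm/\fm^2$. The automorphism $G_{X_1}$ preserves the symmetric form on $X_1$, so $G_{X_1}-1$ is skew modulo $\fm^2$. Thus $\fm/\fm^2$ is a quotient of $\bigwedge^2X_1\cong X_1$, and there is a surjection $\Sym X_1\to\gr\CA$.

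By (\ref{l:sym}) at $x=1$ and by (\ref{e:orth}), both sides have the class $p/(2-t-t^{-1})$. The surjection is therefore an isomorphism.
\end{proof}

\section{The character formula} \label{s:char}

Let $x_1^{\pm1},\dots,x_g^{\pm1}$ be the lifts of the eigenvalues of $\vphi$ on $H=H_1(\Si;\BF)$. They come in inverse pairs because the action is symplectic. Let $e$ be the number of indices $i$ with $x_i=1$, and put
\begin{equation*}
\De(t)=\prod_{i=1}^g\big(t+t^{-1}-x_i-x_i^{-1}\big).
\end{equation*}
This is a monic polynomial of degree $g$ in $y$. Its coefficients are real and lie in a cyclotomic field of conductor prime to $p$. It does not vanish on $T$, and
\begin{equation} \label{e:cong}
t^g\De(t)\equiv P_\vphi(t)\pmod{\fp}.
\end{equation}
We also note that the multiset of the $x_i^{\pm1}$ is stable under $x\mapsto x^p$, since $P_\vphi$ has integer coefficients. Hence, with the value $p$ for the factors at $x=1$,
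\begin{equation} \label{e:frob}
\prod_{x}\frac{1-x^p}{1-x}=p^{2e},\qquad \prod_x(1-xt)(1-xt^{-1})=\De(t)^2,
\end{equation}
where $x$ runs over this multiset.

\begin{lem} \label{l:real}
The eigenvalues of $\rho_c(\vphi)$ are $\fp$-adic units, and the number $b_c=b(\rho_c(\vphi))$ is real.
\end{lem}

\begin{proof}
By (\ref{p:lattice}), the ratios of the eigenvalues of $\rho_c(\vphi)$ are eigenvalues of an automorphism of the lattice $S(X_0)$. They are therefore units. The determinant is a root of unity, so the eigenvalues themselves are units, and the characteristic polynomial has coefficients in $\CO$.

Since $\rho_c(\vphi)$ preserves a nondegenerate hermitian form, the characteristic polynomial of its inverse is the complex conjugate of its own. The two polynomials have the same reduction to $\BF$. Hence $b_c=b(\rho_c(\vphi)^{-1})=\overline{b_c}$.
\end{proof}

\begin{thm} \label{t:char}
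There is a sign $\vep=\pm1$ such that, for all $t\in T$,
\begin{equation*}
\sum_{c=0}^{d-1}b_c\,\chi_c(t)=\frac{\vep\,p^e}{\De(t)} .
\end{equation*}
Equivalently, $b_c=\vep\,p^e\,\langle\chi_c/\De\rangle$ for $0\leq c<d$.
\end{thm}

\begin{proof}
Let $f(t)$ denote the left-hand side. Let $s_c$ be the Brauer character of $\vphi$ on $S(X_c)$. We compute $\sum_cs_c\chi_c(t)$ in two ways.

Over $K$ we use (\ref{p:lattice} (ii)). We have $\sum_c\dim\Hom(X_c\otimes X_a,X_{a'})\,\chi_c=\chi_a\chi_{a'}$ on $T$. Together with (\ref{l:real}) this gives
\begin{equation*}
\sum_cs_c\,\chi_c(t)=\sum_{a,a'}\overline{b_a}\,b_{a'}\,\chi_a(t)\chi_{a'}(t)=f(t)^2 .
\end{equation*}

Over $\BF$ we use (\ref{e:subst}). A substitution of words preserves the augmentation ideal of $\CA^{\otimes2g}$, which is nilpotent by (\ref{p:gr}). We may therefore pass to the associated graded algebra, which is
\begin{equation*}
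(\gr\CA)^{\otimes2g}=\Sym(H\otimes X_1).
\end{equation*}
Modulo the square of the augmentation ideal, a word $w$ satisfies
\begin{equation*}
w(G_1,\dots,G_{2g})-1\equiv\sum_i n_i\,(G_i-1),
\end{equation*}
where the $n_i$ are the exponent sums of $w$. So $\vphi$ acts on the generating object $H\otimes X_1$ through its action on $H$, and this determines its action on the symmetric algebra.

The unipotent part of the action on $H$ has $p$-power order and does not affect Brauer characters. We diagonalize the semisimple part over $\overline\BF$ and apply (\ref{l:sym}) and (\ref{e:frob}):
\begin{equation*}
\sum_cs_c\,\chi_c(t)=\prod_x\ \sum_jx^j\,[\Sym^jX_1](t)=\prod_x\frac{1-x^p}{(1-x)(1-xt)(1-xt^{-1})}=\frac{p^{2e}}{\De(t)^2}.
\end{equation*}

Thus $f(t)\De(t)=\pm p^e$ for each $t\in T$. The coefficients of $f$ and $\De$ lie in a cyclotomic field of conductor prime to $p$, and over such a field all elements of $T$ are Galois conjugate. So the sign does not depend on $t$. The second form of the statement follows from (\ref{e:orth}).
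\end{proof}

\begin{rmk}
For $\vphi=id$ we have $b_c=\dim V_c$ and $e=g$, and the theorem is the Verlinde formula. For instance, in genus two it gives $\dim V_0=(p^3-p)/24$.
\end{rmk}

\section{Mapping classes of infinite order} \label{s:order}

\subsection{Surfaces with boundary}

\begin{thm} \label{t:bdry}
Let $\vphi$ be a mapping class of a surface of genus $g\geq1$ with nonempty boundary. \\
(a) Let $p\geq\max(5,2g+1)$ be prime. If $\rho_c(\vphi)$ has finite order for all $c<\min(d,3g)$, then $P_\vphi$ is congruent modulo $p$ to a product of cyclotomic polynomials. \\
(b) Suppose that $P_\vphi$ has a root off the unit circle, and let $B$ be the largest absolute value of its coefficients. Then for every prime $p>B+4^g$ there is a color $c<3g$ for which $\rho_c(\vphi)$ has infinite order.
\end{thm}

\begin{proof}
We may assume that there is one boundary component.

(a) By (\ref{l:rational}) and (\ref{t:char}), the number $\langle\chi_c/\De\rangle$ is rational for $c<\min(d,3g)$. On $T$ each $\chi_c$ with $c\geq d$ is an integral combination of $\chi_0,\dots,\chi_{d-1}$. Hence $\langle Q/\De\rangle$ is rational for every polynomial $Q\in\BQ[y]$ of degree less than $3g$.

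Let $L$ be a cyclotomic field of conductor prime to $p$ which contains the $x_i$, and let $\si$ be an automorphism of $L$. It extends to an automorphism of $L(\zeta)$ fixing $\zeta$. Applying it, we find
\begin{equation*}
\langle Q/\De\rangle=\langle Q/\De^\si\rangle
\end{equation*}
for all rational $Q$ of degree less than $3g$. By linearity the same holds for all complex $Q$ of degree less than $3g$.

Both $\De$ and $\De^\si$ are monic of degree $g$, so we may take $Q=\De\,\De^\si(\De^\si-\De)$. This gives
\begin{equation*}
\big\langle(\De^\si-\De)^2\big\rangle=0 .
\end{equation*}
The polynomial $\De^\si-\De$ is real and the weights are positive. So it vanishes at $d\geq g$ distinct values of $y$. Its degree is less than $g$, hence it is zero.

Thus $\De$ has rational coefficients. The roots of $t^g\De(t)$ are roots of unity, so it is a product of cyclotomic polynomials. We conclude by (\ref{e:cong}).

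(b) A product of cyclotomic polynomials of degree $2g$ has coefficients of absolute value less than $4^g$, and it differs from $P_\vphi$. The two cannot be congruent modulo a prime $p>B+4^g$. Such a prime satisfies the hypothesis of (a).
\end{proof}

\begin{rmk}
Part (a) depends only on the image of $\vphi$ in $Sp(2g,\BF_p)$. For fixed $g$, only a bounded number of characteristic polynomials modulo $p$ escape it. So, for large $p$, almost every coset of the level $p$ congruence subgroup consists entirely of classes which have infinite order for some color.
\end{rmk}

\subsection{Closed surfaces}

Now only $b_0$ is available. Let $\la_1^{\pm1},\dots,\la_g^{\pm1}$ be the complex roots of $P_\vphi$. They are algebraic units. For $p$ unramified in the splitting field of $P_\vphi$, let $\si_p$ be the Frobenius automorphism of this field at $\fp$.

\begin{thm} \label{t:closed}
Let $\vphi$ be a mapping class of a closed surface of genus $g\geq2$. \\
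(a) If some $\la_i$ is a root of unity and some $\la_j$ is not, then $\rho_0(\vphi)$ has infinite order for all sufficiently large primes $p$. \\
(b) If $\la_1,\dots,\la_g$ are multiplicatively independent, then $\rho_0(\vphi)$ has infinite order for all sufficiently large primes $p$ such that $\si_p$ neither fixes all the $\la_i$ nor inverts all of them.
\end{thm}

\begin{proof}
Let $\Ga$ be the multiplicative group generated by the $\la_i$. In case (b) it is torsion free. In case (a) we replace $\vphi$ by a power so that it becomes torsion free. Put $\Lambda=\{1,\la_1^{\pm1},\dots,\la_g^{\pm1}\}$. We take $p$ so large that it is unramified and the distinct elements of $\Lambda$ are distinct modulo $\fp$. Then $e$ is the number of indices with $\la_i=1$.

We write $[\ga]$ for the element of the group ring $\BQ[\Ga]$ defined by $\ga\in\Ga$. This ring is an integral domain. The map $[\ga]\mapsto\ga^\flat$ is a ring homomorphism to the complex numbers, which we denote by $\flat$. We have $x_i=\la_i^\flat$ and $(\si_p\ga)^\flat=(\ga^\flat)^p$.

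\smallskip
\noindent {\em A residue formula.} Put
\begin{equation*}
F(t)=\frac{2-t-t^{-1}}{\prod_i\big(t+t^{-1}-[\la_i]-[\la_i]^{-1}\big)},\qquad C(z)=\frac{z+1}{z-1}.
\end{equation*}
For an automorphism $\si$ of the splitting field and a variable $s$, define
\begin{equation*}
R_\si(s)=-\sum_{\ga\in\Lambda}\ \Res_{u=0}\ F([\ga]e^u)\,\frac s2\,C([\si\ga]e^{su})\,du .
\end{equation*}
For $\ga\neq1$ the factor $C([\si\ga]e^{su})$ is a power series in $su$. For $\ga=1$ we have $\frac s2C(e^{su})=u^{-1}(1+s^2u^2/12+\cdots)$. Hence $R_\si(s)=N_\si(s)/D$, where $N_\si\in\BQ[\Ga][s]$ and $D$ is a product of differences $[\ga]-[\ga']$ of distinct elements of $\Lambda$. Neither $N_\si$ nor $D$ depends on $p$, and $D^\flat\neq0$.

Consider the form $F^\flat(t)\,\frac p2\,C(t^p)\,dt/t$. Since $g\geq2$, it is regular at $0$ and at $\infty$. Its residue at $t\in T$ is $F^\flat(t)$, and its other poles are among the $\ga^\flat$ with $\ga\in\Lambda$. The residue theorem gives $2p\,\langle1/\De\rangle=R_{\si_p}(p)^\flat$. By (\ref{t:char}),
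\begin{equation} \label{e:b0}
b_0=\tfrac12\,\vep\,p^{e-1}\,R_{\si_p}(p)^\flat .
\end{equation}

\smallskip
\noindent {\em A consequence of finite order.} Suppose that $\rho_0(\vphi)$ has finite order for infinitely many primes $p$ with the same Frobenius $\si_p=\si$. We claim that all coefficients of the polynomial $R_\si(s)$ are rational numbers.

By (\ref{l:rational}) and (\ref{e:b0}), for each such $p$ the number $r_p=R_\si(p)^\flat$ is rational. So the element $N_\si(p)-r_pD$ of $\BQ[\Ga]$ is in the kernel of $\flat$. It is supported in a finite set $E\subset\Ga$ which does not depend on $p$.

We use Mann's theorem \cite{Mn}: if a combination of $n$ roots of unity with nonzero rational coefficients vanishes, and no proper subsum vanishes, then the order of each ratio of two of these roots divides the product of the primes not exceeding $n$. Let $m$ be the product of the primes not exceeding the cardinality of $E$. If $N_\si(p)-r_pD$ is nonzero, then Mann's theorem, applied to a minimal vanishing subsum, gives $\ga\neq\ga'$ in $E$ with $(\ga/\ga')^m\equiv1$ modulo $\fp$. Since $\Ga$ is torsion free, $(\ga/\ga')^m\neq1$, so this happens for only finitely many $p$. Hence $R_\si(p)\in\BQ$ for infinitely many $p$, and the claim follows by interpolation.

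There are finitely many possibilities for $\si$. It remains to find, for each $\si$ allowed in the statement, a coefficient of $R_\si(s)$ which is not constant.

\smallskip
\noindent (a) Here $1\leq e<g$. The terms with $\ga\neq1$ are divisible by $s$. Put $v=e^u+e^{-u}-2$ and $w_i=2-[\la_i]-[\la_i]^{-1}$. Then
\begin{equation*}
R_\si(0)=\Res_{u=0}\ v^{1-e}\prod_{\la_i\neq1}(v+w_i)^{-1}\,\frac{du}u=\big(\kappa+q\big)\prod_{\la_i\neq1}w_i^{-1},
\end{equation*}
where $q$ is a polynomial in the $w_i^{-1}$ without constant term, and $\kappa$ is the constant term of the Laurent series $v^{1-e}$ in $u$.

We have $\kappa\neq0$. This is clear for $e=1$. For $e>1$ it follows, on setting $u=i\theta$, from the positivity of the even Taylor coefficients of $\theta/\sin(\theta/2)$.

Choose a homomorphism $n:\Ga\to\BZ$ which is nonzero on every $\la_i\neq1$, and substitute $z^{n(\ga)}$ for $[\ga]$. As $z\to\infty$ each $w_i$ tends to infinity. So $R_\si(0)$ tends to zero and is nonzero for large $z$. It is therefore not constant.

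\smallskip
\noindent (b) Here $e=0$, and the $[\la_i]$ are independent variables, which we write simply as $\la_i$. Put $y_i=\la_i+\la_i^{-1}$. The term $\ga=1$ vanishes because $F(1)=0$. The other poles are simple, and $\la_i$ and $\la_i^{-1}$ contribute equally. We find
\begin{equation*}
R_\si(s)=s\sum_{i=1}^g\frac{C(\si\la_i)}{C(\la_i)}\ \prod_{j\neq i}\frac1{y_i-y_j}.
\end{equation*}
If $\si\la_i=\la_j^{\pm1}$ for some $j\neq i$, then the $i$-th term has a pole along $\la_j=1$ and no other term has one. Otherwise $\si\la_i=\la_i^{\vep_i}$ for all $i$, with $\vep_i=\pm1$, and $C(\si\la_i)/C(\la_i)=\vep_i$. By hypothesis $\vep_i\neq\vep_j$ for some $i$ and $j$. The sum then has a pole along $y_i=y_j$. In both cases it is not constant.
\end{proof}

\begin{rmk} \label{r:random}
Consider a random walk on the mapping class group, with steps in a finite symmetric generating set containing the identity. With probability tending to one, $P_\vphi$ is irreducible and not cyclotomic, and its Galois group is the full group of $2^gg!$ signed permutations \cite{Ri,JKZ}. By Kronecker's theorem $P_\vphi$ then has a root off the unit circle, so (\ref{t:bdry} (b)) applies.

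This Galois group acts irreducibly on $\BQ^g$ and preserves the span of the multiplicative relations among the $\la_i$. Since the $\la_i$ are not roots of unity, there are no relations, and (\ref{t:closed} (b)) applies as well. By Chebotarev's theorem the primes which it excludes have density $1/(2^{g-1}g!)$. At those primes the formula for $R_\si$ gives $b_0=0$, so the Brauer character of $\vphi$ yields no obstruction.
\end{rmk}

\subsection{Finite covers}

We use Liu's theorem \cite{Li}: if a mapping class has a pseudo-Anosov piece, then it has a lift to some finite cover whose action on homology has an eigenvalue off the unit circle. For pseudo-Anosov classes of surfaces with boundary see also \cite{Ha}.

\begin{thm} \label{t:virtual}
Let $\vphi$ be a mapping class of a surface of negative Euler characteristic, closed or not. The following are equivalent. \\
(a) $\vphi$ has a pseudo-Anosov piece. \\
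(b) A power of $\vphi$ has a lift $\tilde\vphi$ to a finite cover such that, for every sufficiently large prime $p$, the class $\tilde\vphi$ has infinite order in the $SO(3)$ theory for some coloring of the boundary. \\
(c) The same holds for at least one prime $p\geq5$.
\end{thm}

\begin{proof}
Clearly (b) implies (c). If (a) fails, then a power of $\vphi$ is a product of powers of Dehn twists along disjoint curves. The same is then true of a power of any lift. Such twists act by commuting operators of finite order, so (c) fails.

Assume (a), and take the cover given by Liu's theorem. If the boundary is nonempty, we pass to a power of the lift which fixes the boundary pointwise. Capping the boundary removes only eigenvalues equal to $1$, so (\ref{t:bdry} (b)) gives (b).

Let the surface be closed. We first find a second cover on which a lift of a power of $\vphi$ has the homological eigenvalue $1$. If $\vphi$ is reducible, a power of it preserves an essential simple closed curve. This curve has a nonseparating lift to some cover, and a lift of a further power fixes the homology class of that curve. If $\vphi$ is pseudo-Anosov, its mapping torus is hyperbolic by Thurston's theorem. It then has a finite cover with first Betti number at least $2$ \cite{Ag}. This cover is the mapping torus of a lift of a power of $\vphi$, and that lift has the eigenvalue $1$.

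Now take a characteristic finite cover which dominates both covers. A power of $\vphi$ has a lift to it which is compatible with powers of the two given lifts. The rational homology of each of the two covers is a quotient of that of the new one. So the new lift has the eigenvalue $1$ and also an eigenvalue off the unit circle, and (\ref{t:closed} (a)) gives (b).
\end{proof}

\section{The gauge group $SU(N)$} \label{s:SUN}

\begin{thm} \label{t:SUN}
Let $N\geq2$. Let $\vphi$ be a mapping class of a surface with nonempty boundary such that $P_\vphi$ has a root off the unit circle. Then, for every sufficiently large prime $p$, the class $\vphi$ has infinite order in the $SU(N)$ theory at level $p-N$ for some coloring of the boundary.
\end{thm}

We first collect the facts which replace those of Sect.\ref{s:reps}. Throughout, $p$ is large compared with $N$.

The $SU(N)$ theory at level $p-N$ is the product of an abelian theory and the $PSU(N)$ theory \cite{MW,Le}. Up to Galois conjugation, the modular category $\CC^N_K$ of the latter is the quotient by negligible morphisms of the category of tilting modules for $U_q(\mathfrak{sl}_N)$ at $q=\zeta$ with weights in the root lattice. Its simple objects are the Weyl modules with highest weight in the fundamental alcove.

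Tilting modules are also defined over $\CO$. They are sums of indecomposable modules, which reduce to the indecomposable tilting modules of $PGL_N$ over $\BF$, and their morphisms commute with base change \cite{An}. The multiplicity of an alcove Weyl module as a summand of a tilting module is given, over $K$ and over $\BF$, by the same alternating sum of Weyl multiplicities \cite{AP,GeM}. So an indecomposable tilting module over $\CO$ with highest weight outside the alcove becomes negligible over both fields. The image $\CC^N$ of the tilting modules over $\CO$ in $\CC_K^N$ therefore satisfies (\ref{e:split}). Its reduction $\CC^N_\BF$ is the semisimple symmetric quotient of the tilting modules of $PGL_N$. The statements (\ref{p:lattice}) and (\ref{e:subst}) hold for $\CC^N$, with the same proofs.

Restriction to the principal $SL_2$ induces a faithful exact symmetric tensor functor $\omega:\CC^N_\BF\to\CC_\BF$ \cite{EOV}. The adjoint representation $\fg$ has $\omega\fg=X_1\oplus\dots\oplus X_{N-1}$. The values of $[\omega Y]$ on $T$ are the Galois conjugates of the quantum dimension of $Y$. Let $\CA$ now denote the sum of the $Y^*\otimes Y$ over the simple objects of $\CC^N_\BF$, with augmentation ideal $\fm$. The standard formula for the global dimension of the $PSU(N)$ theory reads
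\begin{equation} \label{e:global}
[\omega\CA](t)=p^{N-1}\prod_{i=1}^{N-1}(2-t^i-t^{-i})^{-(N-i)}.
\end{equation}

\begin{prop} \label{p:grN}
The ideal $\fm$ is nilpotent, and $\gr\CA\cong\Sym\fg$.
\end{prop}

\begin{proof}
The ring $\Hom(\one,\CA)$ is again the Grothendieck ring modulo $p$, and it is local. Indeed, by modularity the Grothendieck ring embeds in a product of copies of $\BZ[\zeta]$, by means of the normalized columns of the $S$-matrix. Modulo $1-\zeta$ the braiding is symmetric, so all these homomorphisms reduce to the dimension. There is thus only one maximal ideal above $p$.

Let $\fm^\infty$ be the stable value of the powers of $\fm$. In the finite dimensional commutative algebra $\Hom(\one,\omega\CA)$, let $\eta$ be the primitive idempotent on which the counit equals $1$. The first paragraph of the proof of (\ref{p:gr}) shows that $\eta\cdot\omega\fm$ is nilpotent. Also $1-\eta$ is an idempotent in $\omega\fm$. Hence $\omega\fm^\infty=(1-\eta)\,\omega\CA$, and the annihilator of this ideal is $\eta\,\omega\CA$.

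The functor $\omega$ is exact and faithful, and it preserves annihilators. So $\CA$ is the direct sum of the ideal $\fm^\infty$ and its annihilator. Since $\Hom(\one,\CA)$ is local, $\fm^\infty=0$.

Let $V$ be the standard representation and put $M=V\otimes V^*$. Every simple object is a summand of some $V^{\otimes nN}$. Since $\one$ is a summand of $(V^*)^{\otimes nN}$, it is also a summand of a tensor power of $M$. So the coefficients of $G_M-1$ map onto $\fm/\fm^2$. The automorphism $G_M$ preserves the product of the matrix algebra $M$, so $G_M-1$ is a derivation modulo $\fm^2$. All derivations of a matrix algebra are inner, that is, the sequence
\begin{equation*}
0\longrightarrow\fg\longrightarrow M^*\otimes M\longrightarrow M^*\otimes M^*\otimes M
\end{equation*}
expressing the Leibniz rule is exact. For large $p$ its terms are sums of alcove Weyl modules, so it remains exact in $\CC^N_\BF$. Hence $\fm/\fm^2$ is a quotient of $\fg^*\cong\fg$, and there is a surjection $\Sym\fg\to\gr\CA$.

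By (\ref{l:sym}) at $x=1$, the class of $\omega\Sym\fg=\bigotimes_{c=1}^{N-1}\Sym X_c$ is the right-hand side of (\ref{e:global}). So the surjection is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem (\ref{t:SUN})]
We may assume that there is one boundary component. For a simple object $Y$, let $s_Y$ be the Brauer character of $\vphi$ on $S(Y)$. As in the proof of (\ref{t:char}), the statements (\ref{p:grN}), (\ref{l:sym}) and (\ref{e:frob}) give
\begin{equation*}
\sum_Ys_Y\,[\omega Y](t)=\prod_x\ \prod_{c=1}^{N-1}\frac{1-x^p}{\prod_{i=-c}^c(1-xt^i)}=\frac{p^{2e(N-1)}}{\Pi(t)},
\end{equation*}
where
\begin{equation*}
\Pi(t)=\prod_{i=1}^{N-1}\De(t^i)^{2(N-i)}.
\end{equation*}

Suppose that $\vphi$ has finite order for every boundary color. Then it has finite order on each $S(Y)\otimes K$, by (\ref{p:lattice} (ii)). So all the $s_Y$ are integers, by (\ref{l:rational}), and $\Pi(\zeta)\in\BQ(\zeta+\zeta^{-1})$.

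Now $\Pi$ is a polynomial in $y$ whose degree depends only on $g$ and $N$. Its coefficients lie in a cyclotomic field of conductor prime to $p$, over which $\zeta+\zeta^{-1}$ still has degree $d$. Hence, as soon as $d$ exceeds the degree of $\Pi$, the coefficients of $\Pi$ are rational.

Write $\log(t^g\De(t))=\sum_{n\geq1}a_nt^n$. The series
\begin{equation*}
\sum_{i=1}^{N-1}2(N-i)\sum_{n\geq1}a_nt^{in}
\end{equation*}
is the logarithm of a rational polynomial with constant term $1$. Its coefficient of $t^n$ is $2(N-1)a_n$ plus an integral combination of $a_1,\dots,a_{n-1}$. By induction all the $a_n$ are rational.

So $t^g\De(t)$ is a product of cyclotomic polynomials, and by (\ref{e:cong}) it is congruent to $P_\vphi$ modulo $p$. As in (\ref{t:bdry} (b)), this is impossible for large $p$.
\end{proof}

\end{document}
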